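\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools}
\usepackage[letterpaper,margin=.9in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks,hypertexnames=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]}{\end{proof}}
\renewcommand*{\thesection}{\ifnum\value{part}>0 \thepart.\fi\arabic{section}}
\newcommand{\manuscriptpart}[1]{\refstepcounter{part}\setcounter{section}{0}\section*{Part \thepart.\ #1}}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}\newcommand{\cN}{\mathcal N}\newcommand{\fg}{\mathfrak g}
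\newcommand{\tG}{\widetilde G}\newcommand{\tGa}{\widetilde\Gamma}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Prob}{\operatorname{Prob}}\newcommand{\St}{\operatorname{St}}
\newcommand{\Lie}{\operatorname{Lie}}
\title{Superrigidity of stationary measures\\ for smooth actions of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove a structure theorem for the stationary measures of $C^2$ actions of lattices in higher-rank simple Lie groups on compact manifolds of any dimension. Every ergodic stationary measure is a measure-preserving extension, with completely positive entropy, of a space on which the action extends to the Lie group up to a commuting compact group. When the entropy is zero, the action itself extends measurably, and it is induced from a parabolic subgroup. No invariant measure, hyperbolicity or geometric structure is assumed. Commutators of coarse Lyapunov holonomies show that the unstable conditional measures of the suspension project to the Haar class in every root direction. Lifting along unstable leaves then defines a second, measure-preserving action of the Lie group on the Pinsker factor. Property~(T) applies to this action and produces the compact group.
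\end{abstract}

\section{The extended model}\label{sec:model}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ with finite center and real rank at least two. Suppose that $\Gamma$ acts on a closed manifold $M$ by $C^2$ diffeomorphisms. Fix a maximal connected split torus $A$ and a minimal parabolic subgroup $P=Z_G(A)N$. Let $m_P$ be the probability on $G/P$ invariant under a maximal compact subgroup. By Furstenberg~\cite{Furstenberg}, $(G/P,m_P)$ is the Poisson boundary of a fully supported probability $\theta$ on $\Gamma$. We call a probability $\nu$ on $M$ \emph{stationary} if $\theta*\nu=\nu$. Equivalently,
\[
 \nu=\int_{G/P}\nu_\eta\,dm_P(\eta),\qquad \gamma_*\nu_\eta=\nu_{\gamma\eta}\quad(\gamma\in\Gamma),
\]
for an essentially unique measurable family of probabilities $\nu_\eta$. Every nonempty closed invariant set carries a stationary measure. The invariant measures correspond to the constant families. Fix an ergodic stationary measure $\nu$.

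Let $X=(G\times M)/\Gamma$, with $[g,x]=[g\gamma^{-1},\gamma x]$. Write $\pi:X\to B=G/\Gamma$ for the projection and $\cB$ for the $\sigma$-algebra it generates. Let $\mu$ be the probability on $X$ that projects to Haar measure and has conditional $[g,\cdot]_*\nu_{g^{-1}P}$ over $g\Gamma$. It is invariant and ergodic under $P$. An element $a\in A$ is \emph{generic} if no nonzero Lyapunov functional of $A$ on $(X,\mu)$ vanishes on it. The \emph{entropy} of $\nu$ in the direction $a$ is the fiberwise entropy $h_\mu(a\mid\cB)$. A measurable $\Gamma$-map $f:(M,\nu)\to Y$ defines a $\sigma$-algebra $\cY\supset\cB$ on $(X,\mu)$, generated by $[g,x]\mapsto[g,f(x)]$.

A tilde denotes the preimage in the universal cover $\tG$. The group $\tGa$ acts on $M$ through $\Gamma$.

\begin{theorem}\label{main}
There are a compact metrizable group $K$, a homomorphism $\kappa:\tGa\to K$, a standard Borel $(\tG\times K)$-space $Y$ and a measurable map $f:M\to Y$ with the following properties.
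\begin{enumerate}[label=\textup{(\roman*)}]
\item The measure $f_*\nu$ is quasi-invariant under $\tG\times K$, and
\[
 f(\gamma x)=(\gamma,\kappa(\gamma))\,f(x)\qquad(\gamma\in\tGa,\ \nu\text{-a.e. }x\in M).
\]
\item The extension preserves measure: the conditionals of $\nu$ on the fibers of $f$ satisfy $\gamma_*\nu^{f(x)}=\nu^{f(\gamma x)}$ almost everywhere.
\item The extension has completely positive entropy: $h_\mu(a,\mathcal P\mid\cY)>0$ for every generic $a\in A$ and every finite partition $\mathcal P$ of $X$ that is not $\cY$-measurable.
\end{enumerate}
\end{theorem}

By (iii), every factor of $(M,\nu)$ with zero entropy is a factor of $Y$. If $\nu$ itself has zero entropy, the model is explicit. For a parabolic subgroup $Q\supset P$ and a $(\widetilde Q\times K)$-space $Z$, let $\tG\times_{\widetilde Q}Z$ be the quotient of $\tG\times Z$ by $[gq,z]=[g,qz]$.

\begin{theorem}\label{zero}
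Suppose that $h_\mu(a\mid\cB)=0$ for one generic $a\in A$. Then there are a parabolic subgroup $Q\supset P$, a homomorphism $\kappa$ from $\tGa$ to a compact metrizable group $K$, and a probability-preserving action of $\widetilde Q\times K$ on a space $(Z,\zeta)$ in which all root groups of $Q$ act trivially, such that $(M,\nu)$ is measurably isomorphic to
\[
 \Bigl(\tG\times_{\widetilde Q}Z,\ \int_{G/P}[g,\cdot]_*\zeta\,dm_P(gP)\Bigr),
 \qquad \gamma[g,z]=[\gamma g,\kappa(\gamma)z]\quad(\gamma\in\tGa).
\]
\end{theorem}

This is the conclusion of Margulis superrigidity, with transformations of $(M,\nu)$ in place of matrices. By Ruelle's inequality it holds whenever some generic $a$ has no positive fiberwise exponent. The hypothesis itself allows exponents of both signs, zero exponents and arbitrary resonances with the roots. The space $Z$ cannot be classified further. Any smooth action of $A$ on a closed manifold $Z$ induces a smooth action on $G\times_PZ$, as in Stuck~\cite{Stuck}, and any ergodic $A$-invariant measure on $Z$ with zero entropy then occurs.

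Both theorems are measurable statements. We do not prove that $f$ is continuous or that $K$ is a Lie group. We expect the fibers of $f$ in Theorem~\ref{main} to be homogeneous spaces of finite volume, which would complete the classification in positive entropy. This is not proved here.

\paragraph{Introduction.}
Rodriguez Hertz and Wang~\cite{RHW} proved that a real-analytic action of a higher-rank lattice with an ergodic invariant volume is affine on an open dense set. They announce a classification of all invariant measures of analytic actions, and they note that measures on the suspension invariant under a parabolic subgroup belonged to their project from the beginning. These are the measures $\mu$ above. They exist for every action, whereas already the action on $G/P$ has no invariant probability. The proof in~\cite{RHW} starts from cocycle superrigidity, which is not available for them. The action of $\Gamma$ on $G/P$ is amenable, so its measurable cocycles have no rigidity.

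For measurable actions of $G$, Nevo and Zimmer showed that a stationary measure is either invariant or has a factor $G/Q$ with $Q\ne G$~\cite{NZ}. Under a mixing hypothesis the extension over a suitable $G/Q$ preserves measure, and in general it need not~\cite{NZ99}. Boutonnet and Houdayer~\cite{BH} proved the dichotomy for lattices. These theorems do not describe the cocycle defining the extension. Theorem~\ref{zero} identifies that cocycle for smooth actions of zero entropy, and it needs no mixing. In Theorem~\ref{main}, smoothness is used only to obtain~(iii).

Earlier results for smooth actions without an invariant measure mostly restrict the dimension. For lattices in $\mathrm{SL}(n,\mathbb R)$, Brown, Rodriguez Hertz and Wang found a measure-preserving extension of a flag manifold in dimensions at most $2n-3$~\cite{Projective} and classified the actions in dimension $n-1$~\cite{Boundary}. In dimension $n$, Brown and Lee~\cite{BrownLee} treated actions of positive entropy, and Rodriguez Hertz and Wang~\cite{RHWn} treated analytic actions. For invariant measures, Theorem~\ref{zero} asserts discrete spectrum. For a volume this goes back to Zimmer~\cite{Zimmer91}. Lee and Miller~\cite{LeeMiller} recently showed that a sufficiently smooth action of a Kazhdan group is isometric if it preserves a probability and a measurable metric.

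Several ideas below come from earlier work. The commutator argument of Part~\ref{cond} is the high entropy method of Einsiedler and Katok~\cite{EK}, applied to measure classes. Einsiedler and Lindenstrauss~\cite{EL} combined that method with a Haar factor to classify joinings of homogeneous actions. In the homogeneous case a Lyapunov wall acts isometrically on the corresponding leaves, and Kalinin, Katok and Rodriguez Hertz~\cite{KKRH} recover this for one-dimensional leaves by a time change. We use instead the entropy formula of~\cite{Entropy} and a martingale argument in the spirit of Ledrappier's invariance principle~\cite{Ledrappier}. Steinberg's relations entered rigidity theory in the work of Damjanovi\'c and Katok~\cite{DK}. The estimate in Proposition~\ref{compact} is modeled on the bound for walks on expanders of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}.

\paragraph{Outline of the proof.}
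\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item \textbf{Displacements in the base.}
A negative root group need not preserve $\mu$, so it may move a typical point to an atypical one. The corresponding coarse Lyapunov leaf of $X$ is larger than the orbit, since it also contains fiber directions. Proposition~\ref{haar} shows that almost every displacement in the base is realized by a typical point of this leaf. It follows from computing one conditional measure as a product in two opposite orders.

\item \textbf{A second action of the group.}
Two typical points of a leaf with the same displacement have the same image in the relative Pinsker factor $\bar X$. Lifting displacements therefore defines an action of each maximal horospherical group on $\bar X$. These actions preserve the measure and agree on root groups (Proposition~\ref{horo}). In rank at least two they generate an action $T$ of $\tG$ (Theorem~\ref{second}). In general $T$ is not induced by the given action of $G$ on $X$.

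\item \textbf{The compact group and the factor.}
Unless $T$ is the suspension of an action with discrete spectrum, its spectral gap forces positive entropy (Proposition~\ref{compact}). This gives $K$ and $\kappa$. After extending $X$ by $K$, the Pinsker factor is generated by the base and by the ergodic components of a subgroup $D$ of $G$. We regard these components as probability measures on the extension. The group $\tG\times K$ acts on such measures, and they form the space $Y$ (Lemma~\ref{factor}).
\end{enumerate}

\manuscriptpart{Conditional measures on the suspension}\label{cond}
\noindent\textbf{Outline of Part I.}
Section~\ref{sec:facts} lists the facts we use from smooth ergodic theory. Lemma~\ref{holonomy} shows that holonomy along a fast foliation preserves the conditional measures in the slow direction. Lemma~\ref{span} shows that the displacements of typical points span each root space. Together they give Proposition~\ref{haar}.

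\section{Leaves and entropy}\label{sec:facts}
We write $\chi(a)$ for $\chi(\log a)$ and $\fg_\alpha$ for the restricted root spaces. The \emph{root group} of a root $\alpha$ is $U^{[\alpha]}=\exp\bigoplus_{t>0}\fg_{t\alpha}$. We identify $A$ and the connected unipotent subgroups of $G$ with their connected lifts to $\tG$. We use Moore's theorem~\cite{Moore} in the following form: in a unitary representation of $\tG$, a vector fixed by a root group, or by a nontrivial element of $A$, is fixed by $\tG$.

Throughout Parts~\ref{cond} and~\ref{action}, $D$ is a nontrivial subgroup of $G$ that is generated by root groups and preserves $\mu$. For instance $D$ may be $N$. Let $\cE$ be the $\sigma$-algebra of $D$-invariant sets and put $\cF=\cB\vee\cE$. Both are $A$-invariant. Since $D$ is ergodic on $B$,
\begin{equation}\label{indep}
 \cE\text{ is independent of }\cB .
\end{equation}
By Mautner's lemma, a set invariant under a lattice of $A$ is invariant under $N$ and belongs to $\cE$. In particular the Lyapunov functionals of $A$, which are invariant under $Z_G(A)$, are $P$-invariant and hence constant almost everywhere. They include the roots.

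A \emph{coarse exponent} is a ray through a nonzero Lyapunov functional. For generic $a$ let $\Sigma_a$ be the set of coarse exponents positive on $a$. A nonempty intersection of such sets is \emph{admissible}. Equivalently, it is the set of all coarse exponents in a closed convex cone containing no line. For admissible $\Sigma$ let $U^\Sigma$ be the unipotent group generated by the root groups whose rays lie in $\Sigma$.

The theory of~\cite{LY,Entropy} applies to every ergodic component of $\mu$ under a lattice of $A$. These components project to Haar measure, so the required charts exist also when $\Gamma$ is nonuniform; see~\cite[\S2]{Projective} and~\cite[Proposition~2.5]{Boundary}. By integration, the following facts hold for $\mu$ and for almost all of its $A$-ergodic components.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} Almost every $x$ lies on an injectively immersed leaf $W^\Sigma(x)$. It is the path component of $x$ in the intersection of the unstable manifolds of the elements $a$ with $\Sigma\subset\Sigma_a$ \cite[\S4]{Entropy}. The leaves are $A$-equivariant and increase with $\Sigma$. Each is $U^\Sigma$-invariant and projects to a free $U^\Sigma$-orbit in $B$.
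\item\label{F2} If $\Sigma\subset\Sigma_a$, the standard construction gives a measurable partition $\xi$ with the following properties, where $\xi_n=a^{-n}\xi$. For almost every $x$ the atoms $\xi_n(x)$ are relatively compact neighborhoods of $x$ in $W^\Sigma(x)$. They decrease in $n$, their diameters tend to zero as $n\to\infty$, and they eventually contain any compact part of the leaf as $n\to-\infty$. Cutting the atoms by the leaves of an admissible subset of $\Sigma$ gives such a partition for that subset.
\item\label{F3} For an $A$-invariant $\sigma$-algebra $\cG\supset\cE$, the number $h(a,\Sigma\mid\cG)=H_\mu(\xi_1\mid\xi\vee\cG)$ is finite and does not depend on $\xi$. By~\cite[Theorem~13.1]{Entropy},
\begin{equation}\label{sum}
 h(a,\Sigma\mid\cG)=\sum_{\chi\in\Sigma}h(a,\chi\mid\cG),\qquad
 h(a,\Sigma_a\mid\cG)=h_\mu(a\mid\cG).
\end{equation}
\item\label{F4} Let $\beta$ be an extreme ray of the cone spanned by $\Sigma$, and suppose $\Sigma'=\Sigma\setminus\{\beta\}$ is nonempty. Then $\Sigma'$ is admissible. For $a$ in a nonempty open cone, the exponents in $\beta$ are positive and smaller than all exponents in $\Sigma'$. The strong unstable manifolds of such an $a$ extend the leaves $W^{\Sigma'}$ to a continuous foliation of $W^\Sigma(x)$ \cite[Part~II, \S8]{LY}. Each of its leaves meets $W^\beta(x)$ exactly once, and the resulting projection $p_x:W^\Sigma(x)\to W^\beta(x)$ is continuous.
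\end{enumerate}
The last assertion holds locally in Lyapunov charts, where the plaques are transverse graphs. It holds globally because $a^{-n}$ brings any compact part of the leaf into a chart.

Write $x\sim_\Sigma y$ if $x$ and $y$ lie on one leaf of $W^\Sigma$ and in one atom of $\cE$. The conditionals of $\mu$ for $\xi_{-n}\vee\cE$ fit together to a Radon measure $\mu^\Sigma_x$ on $W^\Sigma(x)$, defined up to a scalar. On a set of full measure, $x\sim_\Sigma y$ implies $\mu^\Sigma_x\propto\mu^\Sigma_y$. The class of the measure $d\mu(x)\,d\mu^\Sigma_x(y)$ on pairs is symmetric, since it is generated by the relative products over the algebras $\xi_{-n}\vee\cE$.

For $y\in W^\Sigma(x)$ define the \emph{displacement} $u(y,x)\in U^\Sigma$ by $\pi(y)=u(y,x)\pi(x)$. It is continuous along the leaf, and
\[
 u(z,x)=u(z,y)u(y,x),\qquad u(ay,ax)=a\,u(y,x)\,a^{-1}\quad(a\in A).
\]
Let $\sigma^\Sigma_x$ be the measure class on $U^\Sigma$ obtained by pushing $\mu^\Sigma_x$ forward under $u(\cdot,x)$. We keep only the class because the image measure need not be locally finite.

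\section{Holonomy along the fast foliation}
\begin{lemma}[Splitting off an extreme ray]\label{holonomy}
Let $\Sigma=\Sigma'\cup\{\beta\}$ be as in \textup{\ref{F4}}, and let $\chi\in\Sigma'$. For almost every $x$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item a Borel set is $\mu_x^\Sigma$-null if and only if it is $\mu_y^{\Sigma'}$-null for $\mu^\beta_x$-almost every $y$;
\item $\sigma^\beta_y=\sigma^\beta_x$ for $\mu_x^\chi$-almost every $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\cE$ contains the $A$-invariant sets, we may replace $\mu$ by an $A$-ergodic component. Almost every element of $A$ is then ergodic~\cite{PughShub}. Choose an ergodic generic $a$ as in \ref{F4}. Take $\xi$ for $\Sigma$, and let $\xi'$ and $\xi''$ be its refinements by $W^{\Sigma'}$ and $W^\beta$. Let $\mu_x,\mu_x',\mu_x''$ be the conditional probabilities for $\xi\vee\cE$, $\xi'\vee\cE$, $\xi''\vee\cE$, and let $h,h',h''$ be the three entropies relative to $\cE$. By \eqref{sum}, $h=h'+h''$. Birkhoff's theorem for the information functions gives, almost everywhere,
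\begin{equation}\label{smb}
 \mu_x(\xi_n(x))=e^{-nh+o(n)},\quad \mu'_x(\xi_n(x))=e^{-nh'+o(n)},\quad
 \mu''_x(\xi''_n(x))=e^{-nh''+o(n)}.
\end{equation}
We compare the projection $\tau_x=(p_x)_*\mu_x$ with the slice $\mu_x''$. Put
\[
 L_n(x)=\tau_x(\xi_n''(x))\big/\mu''_x(\xi''_n(x)).
\]

\smallskip\noindent\textbf{A lower bound for the ratio.}
The $\mu'_y$ are the conditionals of $\mu_x$ on the fibers of $p_x$. For $E=\xi_n(x)$ this gives
\[
 \tau_x(p_xE)\ge\int_E\frac{d\mu_x(y)}{\mu'_y(E)} .
\]
Fix $\epsilon>0$. By \eqref{smb}, with probability tending to one we have $\mu_x(E)\ge e^{-n(h+\epsilon)}$, and $\mu_y'(E)\le e^{-n(h'-\epsilon)}$ on at least half of the mass of $E$. In that case
\[
 \tau_x(p_x\xi_n(x))\ge\tfrac12e^{-n(h''+2\epsilon)} .
\]
By \ref{F2} and continuity of $p_x$, there is $k$ such that $p_x\xi_k(x)\subset\xi''(x)$ with probability at least $1-\epsilon$. By invariance, $p_x\xi_{n+k}(x)\subset\xi_n''(x)$ has the same probability for every $n$. Together with \eqref{smb}, this shows
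\begin{equation}\label{lower}
 \mu\{x:L_n(x)<e^{-\delta n}\}\longrightarrow0\qquad\text{for every }\delta>0 .
\end{equation}

\smallskip\noindent\textbf{Agreement at most scales.}
If $L_n(x)>0$, put
\[
 c_n(x)=\sum_E\sqrt{\mu''_x\bigl(E\mid\xi''_n(x)\bigr)\,\tau_x\bigl(E\mid\xi''_n(x)\bigr)}\in[0,1],
\]
where $E$ runs over the atoms of $\xi''_{n+1}$ of positive $\mu''_x$-measure. Otherwise put $c_n(x)=0$. The conditional expectation of $\sqrt{L_{n+1}}$ given $\xi_n''\vee\cE$ is $c_n\sqrt{L_n}$. Since $ce^{1-c}\le1$ and $L_0\le1$, induction gives
\[
 \int\sqrt{L_n}\,\exp\Bigl(\sum_{j<n}(1-c_j)\Bigr)\,d\mu\le1 .
\]
With \eqref{lower}, this implies that $n^{-1}\sum_{j<n}(1-c_j)$ tends to zero in probability, hence in mean. Choose $n_i\to\infty$ such that $\int(1-c_{n_i+j})\,d\mu\to0$ for each $j\in\mathbb Z$.

The two laws in the definition of $c_n$ differ in total variation by at most $\sqrt{2(1-c_n)}$. Fix $k$ and add these errors over $2k$ consecutive steps. On the atom $\xi''_{n_i-k}(x)$, the laws of $\xi''_{n_i+k}$ under $\tau_x$ and under $\mu''_x$ then differ by an amount that tends to zero in mean.

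Now apply $a^{n_i}$. Let $\tau_x^i$ be the image under $p_x$ of the conditional of $\mu$ for $\xi_{-n_i}\vee\cE$. After passing to a subsequence, the following holds for almost every $x$ and every $k$: on $\xi''_{-k}(x)$, the law of $\xi_k''$ under $\tau^i_x$ converges to its law under $\mu_x^\beta$. The atoms of $\xi''_{-k}$ exhaust the leaf and those of $\xi_k''$ shrink to points. Hence suitable multiples of $\tau_x^i$ converge vaguely to $\mu^\beta_x$.

\smallskip\noindent\textbf{Comparison of two slices.}
If $x\sim_\Sigma y$, then $x$ and $y$ lie in one atom of $\xi_{-n_i}\vee\cE$ for large $i$. The homeomorphism $p_x:W^\beta(y)\to W^\beta(x)$, whose inverse is $p_y$, then carries $\tau_y^i$ to $\tau^i_x$. Thus, on a set of full measure,
\begin{equation}\label{holinv}
 x\sim_\Sigma y\quad\Longrightarrow\quad (p_x)_*\mu_y^\beta\propto\mu^\beta_x .
\end{equation}
Disintegrating $\mu^\Sigma_x$ along $W^\beta$ shows that its image under $p_x$ has the same null sets as $\mu_x^\beta$. Its conditionals on the fibers of $p_x$ are the measures $\mu^{\Sigma'}$. On a set of full measure these depend only on the $\sim_{\Sigma'}$-class, and $\mu^\beta_x$ is carried by that set. This proves (a).

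For (b), let $y\sim_{\Sigma'}x$ and $z\in W^\beta(y)$. The group $U^{\Sigma'}$ is normal in $U^\Sigma$ with complement $U^\beta$. The displacements $u(z,y)$ and $u(p_xz,x)$ lie in $U^\beta$ and agree modulo $U^{\Sigma'}$, so they are equal. Now \eqref{holinv} gives $\sigma_y^\beta=\sigma_x^\beta$.
\end{proof}

Suppose that an admissible $\Sigma$ lies in a plane, and list its rays $\chi_1,\ldots,\chi_r$ in angular order. Part (b), applied to the rays from $\chi_j$ to $\chi_i$, shows that $\sigma^{\chi_i}$ is constant along $W^{\chi_j}$ for $i\ne j$. Apply (a) repeatedly, starting from either end. For almost every $x$ we obtain the equalities of measure classes
\begin{equation}\label{orders}
 \sigma_x^{\chi_r}*\cdots*\sigma_x^{\chi_1}=\sigma^\Sigma_x=\sigma_x^{\chi_1}*\cdots*\sigma_x^{\chi_r}.
\end{equation}

\section{The class of the displacement}
\begin{lemma}[The displacements span]\label{span}
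For each coarse exponent $\chi$ and almost every $x$, no proper connected subgroup of $U^\chi$ normalized by $A$ carries $\sigma_x^\chi$.
\end{lemma}
\begin{proof}
Let $U_x^\chi$ be the smallest connected subgroup normalized by $A$ that carries $\sigma^\chi_x$. Fix a generic $a$, and put $J(U)=\log\det\Ad(a)|_{\Lie U}$. We claim that
\begin{equation}\label{AR}
 h(a,\chi\mid\cE)-h(a,\chi\mid\cF)\le\int J(U_x^\chi)\,d\mu(x)\qquad(\chi\in\Sigma_a).
\end{equation}
By \eqref{sum}, \eqref{indep} and the Abramov--Rokhlin formula, the left sides add up to the Haar entropy of $a$ on $B$. This is $\sum_{\chi\in\Sigma_a}J(U^\chi)$. So \eqref{AR} forces $U_x^\chi=U^\chi$ almost everywhere.

Take $\xi$ for $\chi$ and fix $\epsilon>0$. Choose a finite partition $\cQ$ of $B$ with null boundaries such that $H(\xi_1\mid\xi\vee\cE\vee\cQ)\le h(a,\chi\mid\cF)+\epsilon$. Put $\cQ_n=\bigvee_{0\le j<n}a^{-j}\cQ$. The chain rule gives
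\begin{equation}\label{chain}
 n\,h(a,\chi\mid\cE)\le H(\cQ_n\mid\xi\vee\cE)+n\bigl(h(a,\chi\mid\cF)+\epsilon\bigr).
\end{equation}
Let $O$ be a small symmetric neighborhood of $1$ in $U^\chi$ with $a^{-1}Oa\subset O$. Almost all displacements in the atom of $\xi\vee\cE$ at $x$ lie in a bounded subset of $U^\chi_x$. Divide this subset into at most $C(x)e^{nJ(U_x^\chi)}$ cells, each contained in a right translate of $a^{-n}Oa^n$. The cell of $y$ determines $a^j\pi(y)$ up to an element of $O$, for every $0\le j<n$. It therefore determines the $\cQ$-atom of $a^j\pi(y)$, unless $Oa^j\pi(y)$ meets two atoms. The probability of this exception is independent of $j$ and tends to zero as $O$ shrinks. For small $O$, Fano's inequality gives
\[
 \frac1nH(\cQ_n\mid\xi\vee\cE)\le\epsilon+\int\min\Bigl(\log|\cQ|,\ J(U_x^\chi)+\frac{\log C(x)}n\Bigr)\,d\mu(x).
\]
Substitute this in \eqref{chain}, let $n\to\infty$, and then let $\epsilon\to0$.
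\end{proof}

We need two facts about roots. First, if $\beta$, $\gamma$ and $\beta+\gamma$ are roots, then
\begin{equation}\label{bracket}
 [\fg_\beta,\fg_\gamma]=\fg_{\beta+\gamma}.
\end{equation}
Indeed, a nonzero vector of $\fg_{\beta+\gamma}$ orthogonal to the bracket is annihilated by $\fg_{-\beta}$ and by $\fg_{-\gamma}$. The representation theory of $\mathfrak{sl}_2$ then gives $\langle\beta+\gamma,\beta\rangle\le0$ and $\langle\beta+\gamma,\gamma\rangle\le0$, which is impossible.

Second, suppose that the indivisible roots $\alpha,\beta$ span a plane whose root system is irreducible, and that no root lies strictly between their rays. Then $\{\alpha,-\beta\}$ is a base of that system. Hence $\gamma=\alpha-\beta$ is a root, and $\beta,\gamma$ is a basis of the root lattice of the plane. Every root in the cone spanned by $\beta$ and $\gamma$ is therefore $i\beta+j\gamma$ with integers $i,j\ge0$.

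\begin{proposition}[Haar class of the displacement]\label{haar}
For every admissible $\Sigma$ and almost every $x$, the class $\sigma_x^\Sigma$ is the Haar class of $U^\Sigma$.
\end{proposition}
\begin{proof}
By Lemma~\ref{holonomy}(a) and induction on $|\Sigma|$, it is enough to treat the ray of an indivisible root $\alpha$. Let $\bar\sigma^\alpha_x$ be the image of $\sigma_x^{[\alpha]}$ in $U^{[\alpha]}/\exp\fg_{2\alpha}\cong\fg_\alpha$. Call $\alpha$ \emph{full} if $\bar\sigma_x^\alpha$ is the Lebesgue class for almost every $x$.

\smallskip\noindent\textbf{One root is full.}
Let $U^{[\alpha]}\subset D$. This group preserves $\mu$, each leaf of $W^{[\alpha]}$, and each set in $\cE$. It therefore preserves almost every $\mu_x^{[\alpha]}$ up to scalars. So $\sigma_x^{[\alpha]}$ is invariant under left translations, and $\alpha$ is full.

\smallskip\noindent\textbf{Passing to an adjacent root.}
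Let $\alpha=\beta+\gamma$ be as in the paragraph before the proposition, and suppose that $\beta$ is full. Let $\Sigma$ consist of the coarse exponents in the cone spanned by $\beta$ and $\gamma$. The root spaces with $i\ge2$ or $j\ge2$ form an ideal of $\Lie U^\Sigma$. In the quotient group,
\[
 e^te^we^s=e^se^{w+[t,s]}e^t\qquad(s\in\fg_\beta,\ w\in\fg_\alpha,\ t\in\fg_\gamma).
\]
By \eqref{orders}, the map $(s,w,t)\mapsto(s,w+[t,s],t)$ preserves the class $\bar\sigma_x^\beta\times\bar\sigma_x^\alpha\times\bar\sigma^\gamma_x$. By Fubini, translation by $[t,s]$ preserves $\bar\sigma_x^\alpha$ for almost every $(s,t)$. For almost every $t$, the vectors $s$ with this property form a subgroup of full Lebesgue measure, hence all of $\fg_\beta$. These $t$ span $\fg_\gamma$ by Lemma~\ref{span}. By \eqref{bracket}, every translation of $\fg_\alpha$ preserves $\bar\sigma_x^\alpha$. Thus $\alpha$ is full.

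Going around the plane, we find that all its indivisible roots are full. The root system of $G$ is irreducible of rank at least two. So any two indivisible roots are joined by a chain whose consecutive members are independent and not orthogonal. Hence every indivisible root is full.

\smallskip\noindent\textbf{Doubled roots.}
If $2\alpha$ is a root, the system has type $BC$ and we may write $\alpha=e_1$. Put $\beta=e_1-e_2$ and $\gamma=e_1+e_2$. The roots in their cone are $\beta,\alpha,2\alpha,\gamma$, and $U^{[\alpha]}$ commutes with $U^{[\beta]}$ and $U^{[\gamma]}$. The same argument, now in $U^\Sigma$ itself, shows that $\sigma_x^{[\alpha]}$ is invariant under $\exp\fg_{2\alpha}$. Its image in the quotient is the Lebesgue class, so it is the Haar class.
\end{proof}

\manuscriptpart{A second action on the Pinsker factor}\label{action}
\noindent\textbf{Outline of Part II.}
Lemma~\ref{pinsker} describes the Pinsker factor relative to $\cF$ in terms of leaves. Proposition~\ref{horo} makes each horospherical group act on it. Lemma~\ref{steinberg} shows that compatible actions of these groups come from $\tG$, and Theorem~\ref{second} records the resulting action.

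\section{Lifting along unstable leaves}
\begin{lemma}[The relative Pinsker algebra]\label{pinsker}
The Pinsker $\sigma$-algebra $\Pi$ of a generic $a$ relative to $\cF$ does not depend on $a$. A measurable function is $\Pi$-measurable if and only if, off a null set, it takes equal values at any two points $x\sim_{\Sigma_a}y$ with $\pi(x)=\pi(y)$.
\end{lemma}
\begin{proof}
Let $\cG\supset\cF$ be $A$-invariant and let $\Sigma\subset\Sigma_a$. Then $h(a,\Sigma\mid\cG)\le h(a,\Sigma\mid\cF)$. If equality holds, then $H(\xi_n\mid\xi\vee\cG)=H(\xi_n\mid\xi\vee\cF)$ for all $n\ge0$. So $\xi_n$ and $\cG$ are conditionally independent given $\xi\vee\cF$. Since the $\xi_n$ separate points, $\cG\subset\xi\vee\cF$. By invariance,
\begin{equation}\label{saturated}
 \cG\subset\bigcap_n(\xi_{-n}\vee\cF).
\end{equation}
Conversely, \eqref{saturated} gives equality. The right side of \eqref{saturated} consists of the sets that are essentially saturated by the relation ``$x\sim_\Sigma y$ and $\pi(x)=\pi(y)$''. It is $A$-invariant and depends only on $\Sigma$.

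The relative Pinsker algebra is $A$-invariant, and it is the largest $\cG$ with $h_\mu(a\mid\cG)=h_\mu(a\mid\cF)$. Taking $\Sigma=\Sigma_a$ gives its description by leaves. By \eqref{sum} for $a$ and $a^{-1}$, the same equality holds if and only if \eqref{saturated} holds for every single coarse exponent. This condition does not involve $a$.
\end{proof}

Let $(\bar X,\bar\mu)$ be a standard Borel $A$-space realizing $\Pi$, and write $x\mapsto\bar x$ for the factor map. We regard $\cB$ and $\cE$ also as $\sigma$-algebras on $\bar X$.

\begin{proposition}[Horospherical actions]\label{horo}
For each generic $a$ there is a continuous homomorphism $T_a:U^{\Sigma_a}\to\Aut(\bar X,\bar\mu)$ that covers left translation on $B$ and fixes every set in $\cE$. It satisfies $bT_a(u)b^{-1}=T_a(bub^{-1})$ for $b\in A$. Two of these homomorphisms agree on every root group on which both are defined. If $u$ lies in a root group contained in $D\cap U^{\Sigma_a}$, then $T_a(u)\bar x=\overline{ux}$ almost everywhere.
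\end{proposition}
\begin{proof}
Put $\Sigma=\Sigma_a$ and $U=U^\Sigma$. Choose a Borel set $X'$ of full measure on which the leafwise measures depend only on the $\sim_\Sigma$-class, Proposition~\ref{haar} holds, and $x\mapsto\bar x$ has the property in Lemma~\ref{pinsker}. We may assume that $X'$ carries $\mu_x^\Sigma$ for every $x\in X'$. For $x\in X'$ put
\[
 \Phi_x\bigl(u(y,x)\bigr)=\bar y\qquad(y\in X',\ y\sim_\Sigma x).
\]
This is consistent by Lemma~\ref{pinsker}, and it defines $\Phi_x$ almost everywhere on $U$ by Proposition~\ref{haar}. Its graph is an analytic set, jointly in $x$, so it is measurable. Thus $\Phi_x$ belongs to the standard Borel space $\mathcal S$ of measurable maps $U\to\bar X$ modulo null sets. Let $U$ act on $\mathcal S$ by $(u\cdot\phi)(v)=\phi(vu)$. Then
\begin{equation}\label{shift}
 \Phi_y=u(y,x)\cdot\Phi_x\qquad(x,y\in X',\ x\sim_\Sigma y).
\end{equation}

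\smallskip\noindent\textbf{The map $\Phi$ generates $\Pi$.}
By \eqref{shift} and Lemma~\ref{pinsker}, $x\mapsto\Phi_x$ is $\Pi$-measurable. For the converse, choose a Borel map $\operatorname{ev}:\mathcal S\times U\to\bar X$ such that $\operatorname{ev}(\phi,\cdot)$ represents $\phi$. For almost every $y$ and $\mu_y^\Sigma$-almost every $x$ we have $\bar x=\operatorname{ev}(\Phi_y,u(x,y))$. The measure class on pairs is symmetric. Hence, for almost every $x$,
\[
 \bar x=\operatorname{ev}(u\cdot\Phi_x,u^{-1})\qquad\text{for Haar-almost every }u\in U .
\]
So $\Phi_x$ determines $\bar x$. We identify $(\bar X,\bar\mu)$ with $(\mathcal S,\lambda)$, where $\lambda=\Phi_*\mu$.

\smallskip\noindent\textbf{Invariance of the measure.}
Both marginals of the class on pairs are the class of $\mu$. By \eqref{shift} and Proposition~\ref{haar}, $\lambda$ has the same null sets as $\int_Uu_*\lambda\,du$. Hence $\lambda$ is quasi-invariant, and $u\mapsto u_*\lambda$ is continuous in total variation. An element $b\in A$ acts on $\mathcal S$ by $(b\phi)(v)=b\,\phi(b^{-1}vb)$. It preserves $\lambda$ and conjugates $u$ to $bub^{-1}$. Therefore
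\[
 \|u_*\lambda-\lambda\|=\|(a^{-n}ua^n)_*\lambda-\lambda\|\longrightarrow0 .
\]
Thus $U$ preserves $\lambda$. This action is $T_a$. By construction it covers left translation and fixes the sets in $\cE$.

\smallskip\noindent\textbf{Root groups.}
Let $\chi\in\Sigma$. By \eqref{shift}, $\bar y=T_a(u(y,x))\bar x$ for almost every $x$ and $\mu_x^\chi$-almost every $y$. By Proposition~\ref{haar}, the pair $(x,u(y,x))$ has the class of $\mu$ times Haar measure. This determines $T_a(u)$ for almost every $u\in U^\chi$ without reference to $a$, and then for every $u$ by continuity. If $u\in U^\chi\subset D$, apply \eqref{shift} to $y=ux$.
\end{proof}

\section{Integration to the universal cover}
The algebraic part of the next lemma is due to Steinberg~\cite{Steinberg} and Deodhar~\cite{Deodhar}. We recall the argument in the form needed here.

\begin{lemma}[Compatible horospherical representations]\label{steinberg}
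Suppose that each group $U^{\Sigma_a}$ has a continuous unitary representation on one separable Hilbert space, and that these representations agree on root groups. Then they are restrictions of a continuous unitary representation of $\tG$.
\end{lemma}
\begin{proof}
Let $\St$ be the abstract group obtained by amalgamating the groups $U^{\Sigma_a}$ along the root groups. The representations define a representation $T$ of $\St$, and there is a natural surjection $\St\to\tG$. By \eqref{bracket}, for each root $\alpha$ an element of $\exp\fg_\alpha$ lies, inside some $U^{\Sigma_a}$, in the commutator subgroup of the group generated by two root groups independent of $\alpha$. In particular $\St$ is perfect.

\smallskip\noindent\textbf{The kernel of $\St\to G$ is central.}
Let $\cN$ be the group of elements of $\St$ whose image normalizes $A$ and which conjugate all root elements as their image does. Let $H_\alpha<\St$ be generated by $U^{[\alpha]}$ and $U^{[-\alpha]}$. For a root $\beta$ independent of $\alpha$, the roots $s\alpha+t\beta$ with $t>0$ lie in a positive system together with $\alpha$, and in another together with $-\alpha$. So $H_\alpha$ normalizes the corresponding unipotent group and acts on it as in $G$. By the preceding paragraph, an element of $H_\alpha$ whose image normalizes $A$ therefore lies in $\cN$.

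By the Bruhat decomposition in rank one, every $u\ne1$ in $U^{[-\alpha]}$ now equals $u'n_\alpha u''$, where $u',u''\in U^{[\alpha]}$ and $n_\alpha\in\cN$ represents the reflection in $\alpha$. Let $\alpha$ be simple, $1\ne v\in U^{[\alpha]}$ and $n\in\cN$. If $n^{-1}\alpha>0$, then $n_\alpha vn\in\cN N$. Otherwise, decompose $n_\alpha vn_\alpha^{-1}$ in this way and use $(n_\alpha n)^{-1}\alpha>0$ to get $n_\alpha vn\in N\cN N$. The element $n_\alpha$ permutes the other positive root groups. So $N\cN N$ is stable under left multiplication by $N$ and by the elements $n_\alpha^{\pm1}$, which generate $\St$. Thus $\St=N\cN N$. No nontrivial element of $N$ normalizes $A$. Hence an element of the kernel is conjugate to an element of $\cN$ with trivial image, and such an element is central.

\smallskip\noindent\textbf{Continuity.}
Decompose the Hilbert space over the abelian von Neumann algebra generated by the kernel. In almost every fiber the finitely many groups $U^{\Sigma_a}$ act continuously and compatibly. The kernel acts there by scalars: it suffices to check this on a countable dense set of the words of each fixed shape that have trivial image. Some finite product of one-parameter root subgroups is a submersion to $\tG$ at some point. So $\St\to\tG$ has a local section near $1$ along which $T$ is continuous. In almost every fiber we obtain a continuous projective representation of $\tG$, which lifts to a representation by Bargmann's theorem~\cite{Bargmann}. The lift differs from $T$ by a character of the perfect group $\St$, hence equals $T$. Thus $T$ factors through $\tG$, and the local section shows that it is continuous.
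\end{proof}

\begin{theorem}[The second action]\label{second}
There are a probability-preserving $\tGa$-space $Z_0$ and an isomorphism $\bar X\cong(\tG\times Z_0)/\tGa$ over $B$ with the following properties. Write $T$ for the action of $\tG$ by left translation. Every set in $\cE$ is $T$-invariant, and $T(u)\bar x=\overline{ux}$ almost everywhere for $u$ in a root group of $D$. Each $a\in A$ acts on $\bar X$ as $T(a)\tau_a$, where $\tau_a$ is induced by an automorphism of $Z_0$ commuting with $\tGa$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{steinberg} to the Koopman representations of the $T_a$. The resulting operators are products of automorphisms, so they define a continuous homomorphism $T:\tG\to\Aut(\bar X,\bar\mu)$. It has a point realization~\cite{Mackey}. It covers the transitive action on $B=\tG/\tGa$, so it is induced from an action of $\tGa$ on the fiber~\cite{Zimmer78}. The identity $aT(g)a^{-1}=T(aga^{-1})$ holds on root groups, hence on $\tG$. Thus $\tau_a=T(a)^{-1}a$ commutes with $T$ and acts trivially on $B$. Such a map is induced from the fiber.
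\end{proof}

\manuscriptpart{Realization of the model}\label{real}
\noindent\textbf{Outline of Part III.}
Proposition~\ref{compact} shows that $\tGa$ acts on $Z_0$ through a compact group. Lemma~\ref{factor} associates a factor of $(M,\nu)$ to any compactification of $\tGa$. For the group of Proposition~\ref{compact}, the suspension of this factor is $\bar X$. This gives Theorem~\ref{main}, and a computation of stabilizers gives Theorem~\ref{zero}.

\section{Zero entropy and property (T)}
The groups $\tG$ and $\tGa$ have property~(T)~\cite{BHV}. This section uses no smoothness. With $\tau=1$ and $\cE$ trivial, it shows that any probability-preserving action of $\Gamma$ whose suspension has zero fiberwise entropy has discrete spectrum.

\begin{proposition}[Compactness]\label{compact}
Let $Z_0$ be a probability-preserving $\tGa$-space, and let $T$ be the action of $\tG$ on $\bar X=(\tG\times Z_0)/\tGa$. Let $\cE$ be a $\sigma$-algebra of $T$-invariant sets, and let $\tau$ be an automorphism of $Z_0$ that commutes with $\tGa$ and preserves $\cE$. Suppose that $T(a)\tau$ has zero entropy relative to $\cF=\cB\vee\cE$ for some regular $a\in A$. Then the closure of $\tGa$ in $\Aut(Z_0)$ is compact.
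\end{proposition}
\begin{proof}
Fix a small compact symmetric neighborhood $O$ of $1$ in $\tG$, and write $|\cdot|$ for Haar measure. For $\ell\ge1$ put $b=a^\ell$. Let $o_0,o_1,\ldots$ be independent and uniform in $O$, and put $g_j=o_jbo_{j-1}^{-1}$. Let $\phi$ be the uniform probability on $O^2$, and put $\rho_\ell=\phi*\delta_b*\phi$.

\begin{claim}\label{density}
The law of $(g_1,\ldots,g_n)$ is at most $C^n\rho_\ell^{\otimes n}$, where $C$ is independent of $n$ and $\ell$.
\end{claim}
\begin{claimproof}
Let $J$ be the sum of the positive numbers $\alpha(b)$ over the roots, with multiplicity. In the coordinates of the open Bruhat cell, $|O\cap b^{-n}Ob^n|$ and $|O^2\cap b^{-n}O^2b^n|$ are comparable to $e^{-nJ}$, uniformly in $n$ and $\ell$. We have $obo'=(obw^{-1}b^{-1})\,b\,(wo')$ for every $w\in O\cap b^{-1}Ob$. So the density of $\rho_\ell$ on $ObO$ is at least a constant times $e^{-J}$.

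For fixed $o_0$, the tuple $(g_j)$ has density at most $|O|^{-n}$, and it determines $o_n=g_n\cdots g_1o_0b^{-n}$. Two values of $o_0$ compatible with the same tuple differ by an element of $O^2\cap b^{-n}O^2b^n$. After integration over $o_0$, the density of $(g_j)$ is at most a constant times $|O|^{-n}e^{-nJ}$. It vanishes outside $(ObO)^n$.
\end{claimproof}

\begin{claim}\label{decay}
If a unitary representation $\varpi$ of $\tG$ has no nonzero invariant vector, then $\|\varpi(\rho_\ell)\|\to0$.
\end{claim}
\begin{claimproof}
Otherwise there are $\ell_i\to\infty$ and unit vectors $v_i,w_i$ such that $v=(\varpi(a^{\ell_i})\varpi(\phi)v_i)$ and $w=(\varpi(\phi)w_i)$ are not orthogonal in an ultrapower of $\varpi$. The vector $w$ generates a continuous subrepresentation. By property~(T), $\|\varpi(\psi)\|<1$ for some compactly supported probability density $\psi$. This bound passes to the subrepresentation, which therefore has no nonzero invariant vector. The vector $v$ is fixed by every $u$ with $a^{-n}ua^n\to1$. So is its nonzero projection to the subrepresentation. This contradicts Moore's theorem.
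\end{claimproof}

\noindent\textbf{A set not seen by the discrete spectrum.}
The finite-dimensional $\tGa$-invariant subspaces of $L^2(Z_0)$ span the $L^2$-space of a factor. Let $\cK\supset\cF$ be the $\sigma$-algebra of its suspension. We must show that $\cK$ is the full $\sigma$-algebra. Suppose it is not. For some $0<c\le1/3$, the set where the conditional measure over $\cK$ has no atom of mass greater than $1-c$ has positive measure. This set is invariant under $T$ and $\tau$. Restricting to it preserves the hypotheses, so we may assume that it is all of $\bar X$. We can then choose a measurable $F\subset\bar X$ with
\[
 c\le\mathbb E(\mathbf 1_F\mid\cK)\le1-c .
\]

Choose $k$ such that $\delta=(1-c)^k$ satisfies $C\sqrt\delta\le1/4$. Let $\Omega$ be the relatively independent product of $2k$ copies of $\bar X$ over $\cF$, and put
\[
 E=\{(x_1,y_1,\ldots,x_k,y_k)\in\Omega:\mathbf 1_F(x_i)=\mathbf 1_F(y_i)\text{ for all }i\}.
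\]
Let $\mathsf I$ be the projection of $L^2(\Omega)$ onto the $T$-invariant functions. These functions are $\cK^{\otimes2k}$-measurable. Indeed, over each atom of $\cE$, an invariant vector of a tensor product lies in the product of the parts spanned by finite-dimensional subrepresentations. A Kazhdan group has only countably many finite-dimensional irreducible unitary representations~\cite{BHV}, so the direct integral of these parts is again spanned by finite-dimensional subrepresentations. The conditional probability of $E$ given $\cK^{\otimes 2k}$ is at most $\delta$. Hence $\mathsf I(\mathbf 1_E)\le\delta$. Regarding $\mathbf 1_E$ as a multiplication operator, we get $\|\mathsf I\,\mathbf 1_E\|\le\sqrt\delta$. The same bound holds for each $E_j=\tau^{-\ell j}E$, because $\tau$ commutes with $\mathsf I$.

\smallskip\noindent\textbf{Two estimates for one probability.}
Let $\mathsf M$ be the operator $\mathsf Mf(w)=\int f(T(g)w)\,d\rho_\ell(g)$ on $L^2(\Omega)$. By Claim~\ref{decay}, fix $\ell$ with $C\|\mathsf M-\mathsf I\|\le1/4$. Put $S=T(b)\tau^\ell$. For a random $w\in\Omega$ independent of the $o_j$, let
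\[
 q_n=\mathbb P\{T(o_j)S^jw\in E\text{ for }1\le j\le n\}.
\]
The point $w_0=T(o_0)w$ has the same law as $w$ and is independent of the $o_j$. The event says that $T(g_j\cdots g_1)w_0\in E_j$ for $1\le j\le n$. By Claim~\ref{density},
\[
 q_n\le C^n\int_\Omega\mathsf M\mathbf 1_{E_1}\mathsf M\mathbf 1_{E_2}\cdots\mathsf M\mathbf 1_{E_n}(1)
 \le C^n\bigl(\sqrt\delta+\|\mathsf M-\mathsf I\|\bigr)^n\le2^{-n}.
\]

Let $H_n$ be the entropy of the name $(\mathbf 1_F(T(o_j)S^jx))_{1\le j\le n}$, conditioned on $\cF$ and on the $o_j$. The product of $S$ with the shift on $O^{\mathbb Z}$ has zero entropy relative to the factor generated by $\cF$ and $O^{\mathbb Z}$. Hence $H_n=o(n)$. Two independent samples from a law of entropy $H$ agree with probability at least $e^{-H}$. Jensen's inequality now gives $q_n\ge e^{-kH_n}=e^{-o(n)}$, a contradiction.

Thus $L^2(Z_0)$ is a sum of finite-dimensional representations, and the closure of $\tGa$ is compact.
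\end{proof}

\section{From ergodic components to a factor of the manifold}
If $\nu$ is not invariant, there are a proper parabolic subgroup $R\supset P$ and a measurable $\Gamma$-map $\varphi:(M,\nu)\to G/R$; see~\cite[Theorem~1]{NZ} and~\cite[Theorem~B]{BH}. The stationary measure on $G/R$ is unique, so $\varphi_*\nu_{gP}=\delta_{gR}$ almost everywhere. Let $D_R$ be the unipotent radical of $R$. If $\nu$ is invariant, put $R=D_R=G$, and let $D_R$ act through $\tG$ on the extensions below. In both cases $D_R$ is normal in $R$, is generated by root groups, and preserves $\mu$.

Let $\kappa:\tGa\to K$ be a homomorphism with dense image in a compact metrizable group. Embed $\tGa$ in $L=\tG\times K$ by $\gamma\mapsto(\gamma,\kappa(\gamma))$, and put
\[
 \widehat B=L/\tGa,\qquad\widehat X=(L\times M)/\tGa .
\]
Then $X=K\backslash\widehat X$. Let $\widehat\mu$ be the $K$-invariant lift of $\mu$. It is invariant and ergodic under $\widetilde P\times K$. The group $\tG$ is ergodic on $\widehat B$ because $\kappa$ has dense image, so $D_R$ is ergodic there by Moore's theorem.

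Let $Y=\Prob(\widehat X)$, with its continuous $L$-action. By~\cite{Varadarajan} there is a Borel map $e:\widehat X\to Y$ such that $e=\lambda$ holds $\lambda$-almost everywhere for every ergodic $D_R$-invariant probability $\lambda$. Put $\zeta=e_*\widehat\mu$, so that $\widehat\mu=\int y\,d\zeta(y)$ is the ergodic decomposition. Almost every $y$ projects to Haar measure on $\widehat B$. Hence $e$ is independent of the projection $\widehat\pi:\widehat X\to\widehat B$.

\begin{lemma}[The factor defined by $\kappa$]\label{factor}
There is a map $f:M\to Y$ satisfying \textup{(i)} and \textup{(ii)} of Theorem~\ref{main}, with
\[
 f_*\nu=\int_{G/P}g_*\zeta\,dm_P(gP).
\]
Its $\sigma$-algebra $\cY$ consists of the $K$-invariant sets that are measurable with respect to $(\widehat\pi,e)$. If $\cY$ is the full $\sigma$-algebra of $(X,\mu)$, then $f$ is injective on a set of full $\nu$-measure.
\end{lemma}
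\begin{proof}
\textbf{Definition of the map.}
Write $l=(g,k)$. The lift of $\widehat\mu$ to $L\times M$ is $dl\,d\nu_{g^{-1}P}(x)$. It is carried by the set where $g^{-1}R=\varphi(x)$, a principal $(\widetilde R\times K)$-bundle over $M$. On this bundle put $F(l,x)=l^{-1}e([l,x])$. Each $r\in\widetilde R\times K$ normalizes $D_R$, so $e(rz)=re(z)$ for $\widehat\mu$-almost every $z$. By Fubini, for almost every $(l,x)$ we have $F(rl,x)=F(l,x)$ for Haar-almost every $r$. Thus $F(\cdot,x)$ is essentially constant on $\nu$-almost every fiber. Call its value $f(x)$. Then
\begin{equation}\label{ef}
 e([l,x])=l\,f(x)\qquad(\widehat\mu\text{-a.e.}).
\end{equation}
Since $F(l\gamma^{-1},\gamma x)=\gamma F(l,x)$, we have $f(\gamma x)=(\gamma,\kappa(\gamma))f(x)$.

The measure $\zeta$ is $(\widetilde P\times K)$-invariant. Independence of $e$ and $\widehat\pi$, together with \eqref{ef}, gives $f_*\nu_{g^{-1}P}=l^{-1}_*\zeta$ for almost every $l$. This is the formula for $f_*\nu$, and it shows that $f_*\nu$ is quasi-invariant under $L$. The map $[l,y]\mapsto(l\tGa,ly)$ identifies $(L\times Y)/\tGa$ with $\widehat B\times Y$. By \eqref{ef} it takes $[l,f(x)]$ to $(\widehat\pi,e)([l,x])$. Dividing by $K$ gives the description of $\cY$.

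\smallskip\noindent\textbf{The conditional measures.}
If $y\in Y$ projects to Haar measure, write its lift to $L\times M$ as $dl\,dy_l(x)$. Take compact neighborhoods $O_i$ shrinking to $1$ in $L$, and put
\[
 \nu^y=\lim_i\frac1{|O_i|}\int_{O_i}y_l\,dl
\]
whenever the weak limit exists. For $l^{-1}y$, these are the averages of $l'\mapsto y_{l'}$ over $lO_i$. They converge to $y_l$ locally in measure as functions of $l$. After passing to a subsequence of the $O_i$, we have $\nu^{l^{-1}y}=y_l$ for $\zeta$-almost every $y$ and almost every $l$. Now $\nu_{g^{-1}P}=\int y_l\,d\zeta(y)$, and $y_l$ is carried by $f^{-1}(l^{-1}y)$ by \eqref{ef}. So the single family $\nu^y$ disintegrates almost every $\nu_\eta$ over $f$, and hence also $\nu$. Since $\gamma_*\nu_\eta=\nu_{\gamma\eta}$, uniqueness of disintegration gives (ii). If $\cY$ is the full $\sigma$-algebra, then almost every $\nu^y$ is a point mass.
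\end{proof}

Let $D$ be as in Part~\ref{cond}. The factor $\bar X$ has zero entropy relative to $\cF$, so Proposition~\ref{compact} applies to the space $Z_0$ of Theorem~\ref{second}. Let $K$ be the closure of $\tGa$ in $\Aut(Z_0)$, realized as a group of point transformations, and let $\kappa$ be the natural homomorphism. We call $\kappa$ the \emph{compactification given by $D$}. For this choice the factor map $X\to\bar X$ lifts to
\begin{equation}\label{split}
 \widehat X\longrightarrow(L\times Z_0)/\tGa\cong\widehat B\times Z_0,
 \qquad[(g,k),z]\longmapsto\bigl((g,k)\tGa,\,kz\bigr).
\end{equation}
By Theorem~\ref{second}, the root groups of $D$ act on the first coordinate alone.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $D=D_R$ and the compactification given by $D$. Lemma~\ref{factor} gives (i) and (ii). We show that $\cY=\Pi$.

The second coordinate of \eqref{split} is $D$-invariant, so it is a function of $e$. A set in $\Pi$ therefore lifts to a $K$-invariant set measurable with respect to $(\widehat\pi,e)$. Hence $\Pi\subset\cY$.

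Conversely, give $\widehat B\times Y$ the product of Haar measure and $\zeta$. The compact group $K\times K$ acts on it, preserves the measure and commutes with $A$. Its invariant sets form the algebra $\cB\vee\cE=\cF$. So $\widehat B\times Y$ is an isometric extension of $\cF$ and has zero relative entropy. Hence $\cY\subset\Pi$.

A partition with zero entropy relative to $\Pi$ has zero entropy relative to $\cF$, by the Abramov--Rokhlin formula. It is therefore $\Pi$-measurable. By Lemma~\ref{pinsker} this holds for every generic $a$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zero}]
Take the compactification given by $D=N$. Since $h_\mu(a\mid\cF)\le h_\mu(a\mid\cB)=0$, we have $\bar X=X$, and \eqref{split} is an isomorphism. The $N$-ergodic components of $\widehat\mu$ are therefore the Haar measures on the sets $\widehat B\times\{z\}$. They are also the $D_R$-ergodic components. If $R\ne G$, this is because $D_R\subset N$ is ergodic on $\widehat B$. If $R=G$, it follows from Moore's theorem. Thus $(\widehat\pi,e)$ generates the full $\sigma$-algebra, and $N$ fixes $\zeta$-almost every $y\in Y$. By Lemma~\ref{factor}, $f$ is an isomorphism onto $(Y,f_*\nu)$.

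\smallskip\noindent\textbf{The parabolic subgroup.}
For $y\in Y$ let $H_y<\tG$ be generated by the conjugates of $N$ that fix $y$. Then $H_{(g,k)y}=gH_yg^{-1}$. Suppose that $N$ fixes $y$. By the Bruhat decomposition, every conjugate of $N$ is $N$-conjugate to $wNw^{-1}$ for some $w$ in the Weyl group. So $H_y$ is generated by $N$ and some of the groups $wNw^{-1}$. There are finitely many such subgroups, and all are normalized by $\widetilde P$. By ergodicity of $\zeta$ under $\widetilde P\times K$, the group $H_y$ equals one group $H$ almost everywhere.

The normalizer of $H$ contains $\widetilde P$, so it is $\widetilde Q$ for a parabolic subgroup $Q\supset P$. The group $H$ contains all $\widetilde Q$-conjugates of $N$, hence all root groups of $Q$, and $\widetilde Q=\widetilde PH$. Put $Z=\{y\in Y:Ny=y,\ H_y=H\}$. This Borel set is invariant under $\widetilde Q\times K$ and carries $\zeta$. Since $H$ acts trivially on it, $\widetilde Q\times K$ preserves $\zeta$. If $gZ$ meets $Z$, then $g$ normalizes $H$. Hence $[g,z]\mapsto gz$ is an injective Borel map from $\tG\times_{\widetilde Q}Z$ to $Y$. It is $L$-equivariant, and by Lemma~\ref{factor} it carries the measure in Theorem~\ref{zero} to $f_*\nu$.
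\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, \emph{Deterministic simulation in LOGSPACE}, Proc. 19th ACM Symposium on Theory of Computing (1987).
\bibitem{Bargmann} V. Bargmann, \emph{On unitary ray representations of continuous groups}, Ann. of Math. 59 (1954).
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.
\bibitem{BH} R. Boutonnet and C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES 133 (2021).
\bibitem{BrownLee} A. Brown and H. Lee, \emph{Positive entropy actions by higher-rank lattices}, arXiv:2409.05991.
\bibitem{Projective} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).
\bibitem{Entropy} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Smooth ergodic theory of $\mathbb Z^d$-actions}, J. Mod. Dyn. 19 (2023).
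\bibitem{Boundary} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Boundary actions by higher-rank lattices}, arXiv:2405.16202.
\bibitem{DK} D. Damjanovi\'c and A. Katok, \emph{Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\mathbb R^k$ actions}, Discrete Contin. Dyn. Syst. 13 (2005).
\bibitem{Deodhar} V. Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. 100 (1978).
\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{Joinings of higher-rank diagonalizable actions on locally homogeneous spaces}, Duke Math. J. 138 (2007).
\bibitem{Furstenberg} H. Furstenberg, \emph{Poisson boundaries and envelopes of discrete groups}, Bull. Amer. Math. Soc. 73 (1967).
\bibitem{KKRH} B. Kalinin, A. Katok and F. Rodriguez Hertz, \emph{Nonuniform measure rigidity}, Ann. of Math. 174 (2011).
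\bibitem{Ledrappier} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, I and II}, Ann. of Math. 122 (1985).
\bibitem{LeeMiller} H. Lee and N. Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.
\bibitem{Mackey} G. Mackey, \emph{Point realizations of transformation groups}, Illinois J. Math. 6 (1962).
\bibitem{Moore} C. Moore, \emph{The Mautner phenomenon for general unitary representations}, Pacific J. Math. 86 (1980).
\bibitem{NZ99} A. Nevo and R. Zimmer, \emph{Homogenous projective factors for actions of semi-simple Lie groups}, Invent. Math. 138 (1999).
\bibitem{NZ} A. Nevo and R. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. 156 (2002).
\bibitem{PughShub} C. Pugh and M. Shub, \emph{Ergodic elements of ergodic actions}, Compositio Math. 23 (1971).
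\bibitem{RHW} F. Rodriguez Hertz and Z. Wang, \emph{Real-analytic actions of higher-rank lattices preserving an ergodic volume}, arXiv:2611.27557.
\bibitem{RHWn} F. Rodriguez Hertz and Z. Wang, \emph{Real-analytic actions of lattices in $\mathrm{SL}(n,\mathbb R)$ on compact $n$-manifolds}, arXiv:2611.27055.
\bibitem{Steinberg} R. Steinberg, \emph{G\'en\'erateurs, relations et rev\^etements de groupes alg\'ebriques}, Colloque sur la th\'eorie des groupes alg\'ebriques, Bruxelles, 1962.
\bibitem{Stuck} G. Stuck, \emph{Minimal actions of semisimple groups}, Ergodic Theory Dynam. Systems 16 (1996).
\bibitem{Varadarajan} V. Varadarajan, \emph{Groups of automorphisms of Borel spaces}, Trans. Amer. Math. Soc. 109 (1963).
\bibitem{Zimmer78} R. Zimmer, \emph{Induced and amenable ergodic actions of Lie groups}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem{Zimmer91} R. Zimmer, \emph{Spectrum, entropy, and geometric structures for smooth actions of Kazhdan groups}, Israel J. Math. 75 (1991).
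\end{thebibliography}
\end{document}
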